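\documentclass[a4paper, 10pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\Cell}{Cell}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb{Z}}
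\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\heck}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\HC}{\mathbf{H}}
\newcommand{\JC}{\mathbf{J}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fW}{{}^{\mathrm f}W}
\newcommand{\kl}[1]{\underline{H}_{#1}}
\newcommand{\pkl}[1]{{}^{p}\underline{H}_{#1}}
\newcommand{\OB}[1]{{}^{\cO}\!B_{#1}}
\newcommand{\cle}[2][p]{\mathrel{\overset{#1}{\underset{#2}{\leqslant}}}}
\newcommand{\ceq}[2][p]{\mathrel{\overset{#1}{\underset{#2}{\sim}}}}

\begin{document}

\title{The $p$-Cells of Affine Weyl Groups in Large Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the left, right and two-sided $p$-cells of every affine Weyl group for
all but finitely many primes $p$. Two-sided $p$-cells are parametrized by sequences of
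commuting homomorphisms $\SL_2 \to G$ whose connected centralizer is a torus. Each of
them is a finite union of pairwise incomparable left $p$-cells (Property A) and contains
exactly one antispherical right $p$-cell. These results follow from a formula for the
$p$-canonical basis modulo lower Kazhdan--Lusztig cells in terms of tilting modules for
the reductive centralizers of nilpotent elements.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a complex semisimple group of adjoint type, with Weyl group $W_{\mathrm f}$
and root lattice $Q$. Let $W = W_{\mathrm f} \ltimes Q$ be its affine Weyl group and
$\fW$ the set of elements $w$ that are minimal in $W_{\mathrm f} w$. The Kazhdan--Lusztig
cells of $W$ are described by a series of theorems of Lusztig. Two-sided cells correspond
to conjugacy classes of homomorphisms $\SL_2 \to G$ (see \cite{Lus89}). Each of them is a
finite union of left cells, these are pairwise incomparable (see \cite{Lus87}), and each
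two-sided cell meets $\fW$ in a single right cell (see \cite{LX88}). In this paper we
prove analogues of all four statements for the $p$-canonical basis.

Cells for the $p$-canonical basis were studied systematically by Jensen in \cite{Jen20a}.
In \cite{Jen20b} he proved the incomparability statement, called Property A, for finite
Weyl groups by means of the Perron--Frobenius theorem. Further results in finite type can
be found in \cite{JP, EJ21, MRT26}. For a finite Weyl group and large $p$ the $p$-cells
are the Kazhdan--Lusztig cells, because the two bases agree. For an affine Weyl group this
never happens: however large $p$ is, the two bases differ and there are infinitely many
two-sided $p$-cells.

Call a sequence $\phi = (\phi_0, \phi_1, \dots)$ of homomorphisms $\SL_2 \to G$
\emph{complete} if their images commute with each other, almost all $\phi_i$ are trivial,
and the identity component of the common centralizer $Z_G(\phi)$ is a torus. Let
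$\Phi(G)$ be the set of conjugacy classes of complete sequences. Our main result is the
following:

\begin{thm}\label{thmMain}
For all but finitely many primes $p$ the following statements hold.
\begin{enumerate}
\item There is a bijection $\phi \mapsto J_\phi$ from $\Phi(G)$ to the set of two-sided
      $p$-cells of $W$. The $p$-cell $J_\phi$ lies in the Kazhdan--Lusztig cell attached
      to $\phi_0$.
\item There is a finite $Z_G(\phi_0)$-set $Y$, independent of $p$, such that the left
      $p$-cells in $J_\phi$ are in bijection with the orbits of $Z_G(\phi)$ on $Y$. In
      particular, their number is finite.
\item If $x \cle{L} w$ and $x \ceq{LR} w$, then $x \ceq{L} w$.
\item The intersection $J_\phi \cap \fW$ is a single right $p$-cell.
\end{enumerate}
\end{thm}

Theorem \ref{thmOrder} below is more precise. It describes the three $p$-cell preorders
on each two-sided Kazhdan--Lusztig cell, and so says to which $p$-cells a given element
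belongs.

We deduce these results from a formula for the $p$-canonical basis. Let $\bc$ be the
Kazhdan--Lusztig cell attached to $\phi_0$ and put $F = Z_G(\phi_0)$. By work of
Bezrukavnikov and Ostrik (see \cite{Bez04, BO04, Bez09}) there is a semisimple algebra
$A$ with an action of $F$ such that the elements $x \in \bc$ label the simple
$F$-equivariant $A$-bimodules $L_x$. The set $Y$ above is the set of simple factors
of $A$. For large $p$, both $F$ and $A$ have models over $\overline{\Z}_p$, and it makes
sense to speak of tilting bimodules.

\begin{thm}\label{thmBasis}
For all but finitely many primes $p$, the indecomposable tilting $A$-bimodules over
$\overline{\Z}_p$ can be labelled $T_w$, $w \in \bc$, in such a way that
\[ \pkl{w} \equiv \sum_{x \in \bc} [T_w \otimes \C : L_x] \, \kl{x} \]
modulo the span of the Kazhdan--Lusztig basis elements in lower two-sided cells. The
bimodules $T_w$ and $L_w$ have the same highest weights.
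\end{thm}

Earlier work in affine type has concentrated on the \emph{antispherical} right $p$-cells,
those contained in $\fW$. For $p$ larger than the Coxeter number they correspond to
Andersen's cells of tilting modules (see \cite{And04, AHR19}). Part (iv) of Theorem
\ref{thmMain} shows that, for large $p$, cells of tilting modules are therefore in
bijection with two-sided $p$-cells. Achar, Hardesty and Riche proposed in \cite{AHR18}
that antispherical $p$-cells should be governed by tilting modules for centralizers, and
the recursive shape of our answer is the one their conjectures suggest. The closest
result to Theorem \ref{thmBasis} is due to Achar and Hardesty \cite{AH24}. In the language
of coherent sheaves on the nilpotent cone, it treats the elements of
$\fW \cap (\fW)^{-1}$ for $p$ larger than the Coxeter number. For the lowest two-sided
cell, Theorem \ref{thmBasis} is closely related to Donkin's tensor product formula
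\cite{Don93} and to the theorem of \cite{JMW16} on parity sheaves on the affine
Grassmannian.

Our proof does not use \cite{AH24}, and it takes all of its geometric input on $A$ and $F$
from characteristic $0$. We first show that the Hecke category over $\overline{\Z}_p$
gives an integral form of Lusztig's tensor category of $\bc$. We then prove that $\Rep(F)$
has only one integral form containing a certain finite set of morphisms, namely the
category of tilting modules. The finite set is independent of $p$. Thus finitely many
integrality conditions determine infinitely many $p$-canonical basis elements.

The argument gives no numerical bound for the excluded primes, and we do not determine the
order between $p$-cells lying in different Kazhdan--Lusztig cells. Some primes do have to
be excluded: part (iv) of Theorem \ref{thmMain} is false in type $\widetilde{G}_2$ for
$p = 3$. We also show that Property A fails for some crystallographic Coxeter systems of
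rank $3$, so it is not a formal property of the $p$-canonical basis.

\subsection{Structure of the Paper}

\begin{description}
\item[Section \ref{secBack}] We fix notation and collect the results on cells, truncated
      convolution and tilting modules that are used later.
\item[Section \ref{secIntegral}] We show that Kazhdan--Lusztig cells are unions of
      $p$-cells for large $p$ and construct the integral form of Lusztig's category.
\item[Section \ref{secRigid}] We characterize tilting modules among the integral forms of
      the representation category of a reductive group.
\item[Section \ref{secBasis}] We combine the two previous sections to prove Theorem
      \ref{thmBasis}.
\item[Section \ref{secCells}] We determine the $p$-cell preorders and prove Theorem
      \ref{thmMain}.
\item[Section \ref{secEx}] We give examples and the two counterexamples.
\end{description}

\section{Background}\label{secBack}

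\subsection{Affine Weyl Groups and Kazhdan--Lusztig Cells}

We view $(W,S)$ as the Coxeter system of the untwisted affine Cartan matrix of the group
Langlands dual to $G$. Fix a Kac--Moody root datum for this matrix in which the simple
roots $\alpha_s$ and the simple coroots $\alpha_s^\vee$ are linearly independent. Fix also
an element $\xi$ of its character lattice with $\alpha_s^\vee(\xi) > 0$ for all $s \in S$.

Our conventions for the Hecke algebra $\heck$ over $\Z[v,v^{-1}]$, its Kazhdan--Lusztig
basis $\{\kl{w}\}$ and its $p$-canonical basis $\{\pkl{w}\}$ are those of
\cite{JW17, Jen20b}. We write $x \cle{L} w$ if $\pkl{x}$ occurs in $h\,\pkl{w}$ for some
$h \in \heck$, and we define $\cle{R}$ and $\cle{LR}$ similarly. The superscript $0$
refers to the Kazhdan--Lusztig basis. By Bernstein's presentation, $\heck$ is a finitely
generated left and right module over a Laurent polynomial ring, so it is Noetherian.

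Let $\bc$ be a two-sided Kazhdan--Lusztig cell and $a$ the value of Lusztig's
$\mathbf{a}$-function on it. The cell bimodule $\heck(\bc)$ has basis
$\{\kl{w}\}_{w \in \bc}$. We need the following facts (see \cite{Lus87},
\cite[Chapters 13--18]{Lus03} and \cite{LX88}):

\begin{thm}\label{thmKL}
\begin{enumerate}
\item The group $W$ has finitely many left cells. Each left cell $\Gamma$ contains a
      unique distinguished involution $d_\Gamma$.
\item For $x,y,z \in \bc$ the coefficient of $\kl{z}$ in $\kl{x}\kl{y}$ has degree at
      most $a$. The coefficients of $v^a$ are the structure constants of a ring $\cJ$ with
      basis $\{t_w\}_{w \in \bc}$ and unit $\sum_{\Gamma \subseteq \bc} t_{d_\Gamma}$. For
      $w \in \bc$, the product $t_w t_{d_\Gamma}$ is $t_w$ if $w \in \Gamma$ and $0$
      otherwise.
\item Identify $\heck(\bc)$ with $\cJ[v,v^{-1}]$ via $\kl{w} \mapsto t_w$. Then the left
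      (resp. right) action of any $h \in \heck$ is left (resp. right) multiplication by an
      element of $\cJ[v,v^{-1}]$.
\item Every left cell in $\bc$ meets every right cell in $\bc$. The set $\bc \cap \fW$ is
      a right cell.
\end{enumerate}
\end{thm}

The ring $\cJ$ is finitely generated. Indeed, $\heck(\bc)$ is a finitely generated left
$\heck$-module. By (iii), the $t_w$ occurring in a finite set of module generators, or in
the elements through which the $\kl{s}$ act, generate $\cJ$.

\subsection{Large Primes}

Throughout, $\cO$ denotes a subring of $\C$ which is the image of $\overline{\Z}_p$ under
an isomorphism $\overline{\mathbb{Q}}_p \cong \C$, for some odd prime $p$. It is a
henselian valuation ring with maximal ideal $\mathfrak{m}$ and residue field
$k = \overline{\mathbb{F}}_p$.

\begin{defn}
A statement holds \emph{for large $\cO$} if there is a finitely generated subring
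$\Lambda \subset \C$ such that it holds whenever $\Lambda \subseteq \cO$.
\end{defn}

Given $\Lambda$, all but finitely many $p$ admit a ring $\cO$ containing it. To see this,
use Noether normalization to write $\Lambda[1/N]$ as a finite extension of a polynomial
ring $\Z[1/N][u_1,\dots,u_r]$. For $p \nmid N$, choose the isomorphism so that the $u_i$
correspond to algebraically independent elements of $\Z_p$. Hence a statement about the
$p$-canonical basis that holds for large $\cO$ holds for almost all $p$. By inverting
integers in $\Lambda$ we may always assume that $p$ exceeds a given bound.

\subsection{The Diagrammatic Category of Soergel Bimodules}

Let $\HC$ and $\HC_\cO$ be the diagrammatic categories of Soergel bimodules over $\C$ and
over $\cO$ (see \cite{EW16, JW17}). We write $MN$ for the monoidal product of two objects
and $\Hom^i(M,N) = \Hom(M,N(i))$. In each degree, the morphisms between Bott--Samelson
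objects form a free module of finite rank, compatibly with extension of scalars.

Both categories are Krull--Schmidt. Up to shift, their indecomposable objects are $B_w$
and $\OB{w}$ respectively, for $w \in W$. The class of $B_w$ is $\kl{w}$. The space
$\Hom^i(B_x,B_y)$ vanishes for $i<0$, and $\dim \Hom^0(B_x,B_y) = \delta_{x,y}$ (see
\cite{EW14}). The class of $\OB{w}$, and of its complexification, is $\pkl{w}$. Therefore
$\pkl{w}$ is the sum of $\kl{w}$ and a combination of the $\kl{x}$, $x<w$, with
coefficients in $\Z_{\geqslant 0}[v,v^{-1}]$. The structure constants of the $p$-canonical
basis lie in $\Z_{\geqslant 0}[v,v^{-1}]$ as well.

A morphism between Bott--Samelson objects over $\C$ is a finite linear combination of
diagrams, so it is defined over $\cO$ for large $\cO$. Applied to the idempotent defining
$B_w$, this shows that $\pkl{w} = \kl{w}$ for fixed $w$ and large $\cO$.

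\subsection{Truncated Convolution}\label{secTrunc}

Let $\HC^{\bc}$ be the quotient of $\HC$ by the morphisms factoring through sums of shifts
of those $B_w$ for which $w$ is not above or in $\bc$ in the two-sided order. It is a
monoidal category. Let $\JC \subseteq \HC^{\bc}$ be the semisimple category whose objects
are the sums of unshifted $B_w$ with $w \in \bc$, and whose morphisms are those of degree
$0$. For $M,N \in \JC$, Theorem \ref{thmKL} (ii) gives a decomposition in $\HC^\bc$
\begin{equation}\label{eqDecomp}
   MN \cong \bigoplus_{i=-a}^{a} Z_i(i), \qquad Z_i \in \JC.
\end{equation}
Put $M * N = Z_{-a}$. The projection $\pi_{M,N} : MN \to M*N$ has degree $-a$, and every
morphism of degree $-a$ from $MN$ to an object of $\JC$ factors uniquely through it. In
the same way, $(M*N)*P$ and $M*(N*P)$ both receive a universal morphism of degree $-2a$
from $MNP$. This defines an associativity constraint.

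The category $\HC$ is equivalent to the category of equivariant semisimple complexes on
the affine flag variety (see \cite[Part III]{RW18}). Under this equivalence $(\JC,*)$
becomes the category constructed by Lusztig in \cite{Lus97}. It is monoidal with unit
$D = \bigoplus_{\Gamma \subseteq \bc} B_{d_\Gamma}$, its Grothendieck ring is $\cJ$, and
it is rigid (see \cite{BO04, EW21}). Composing $\pi$ with the unit constraints gives
morphisms $l_M : DM \to M$ and $r_M : MD \to M$ of degree $-a$. The coherence of the unit
constraints says that
\begin{gather}
 \pi_{M,N} \circ (r_M \otimes 1) = \pi_{M,N} \circ (1 \otimes l_N), \label{eqTriangle}\\
 l_{M*N} \circ (1 \otimes \pi_{M,N}) = \pi_{M,N} \circ (l_M \otimes 1), \qquad
 r_{M*N} \circ (\pi_{M,N} \otimes 1) = \pi_{M,N} \circ (1 \otimes r_N). \label{eqUnit}
\end{gather}

Let $\eta$ denote the endomorphism of degree $2a$ of a product $MN$ given by
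multiplication by $\xi^a$ between the two factors. The relative hard Lefschetz theorem
(see \cite{EW21}) gives:

\begin{thm}\label{thmRHL}
In \eqref{eqDecomp}, the component $Z_a \to Z_{-a}$ of $\eta$ is an isomorphism.
\end{thm}

Let $d_0$ be the distinguished involution in $\bc \cap \fW$, and let
$\JC^0 \subseteq \JC$ consist of the sums of the $B_w$ with
$w \in \bc \cap \fW \cap (\fW)^{-1}$. It is a monoidal category with unit $B_{d_0}$. Let
$\phi_0 : \SL_2 \to G$ correspond to $\bc$, and put $F = Z_G(\phi_0)$. The lowest
two-sided cell corresponds to the trivial homomorphism. We use the following theorem of
Bezrukavnikov (see \cite{Bez04, Bez09}):

\begin{thm}\label{thmBez}
There is a monoidal equivalence $\JC^0 \simeq \Rep(F)$.
\end{thm}

The equivalence is obtained by Tannakian reconstruction from Gaitsgory's central sheaves
and their monodromy, and it is well defined up to conjugation. By transport of structure,
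the resulting labelling of $\fW \cap (\fW)^{-1}$ by conjugacy classes of pairs
$(\phi_0, L)$, with $L$ an irreducible representation of $Z_G(\phi_0)$, commutes with the
diagram automorphisms of $G$.

\subsection{Two Lemmata on Monoidal Categories}

Let $\mathbf{C}$ be an additive, idempotent complete monoidal category. For an object $N$
with dual $N^\vee$, we write $\ev : N^\vee N \to \one$ for the evaluation. Both lemmata
are standard.

\begin{lem}\label{lemSplit}
An object $M$ is a summand of $XN$ for some $X$ if and only if
$1 \otimes \ev : MN^\vee N \to M$ has a section.
\end{lem}
\begin{proof}
For $M = XN$ the coevaluation gives a section, and having a section passes to summands of
$M$ by naturality. For the converse take $X = MN^\vee$.
\end{proof}

\begin{lem}\label{lemMorita}
Let $e$ be a summand of $\one$ and let $P \in e\mathbf{C}$ be an object whose evaluation
$P^\vee P \to \one$ has a section. Then $A = PP^\vee$ is a separable algebra in
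$e\mathbf{C}e$, and $X \mapsto PXP^\vee$ is a monoidal equivalence from $\mathbf{C}$ to
the category of $A$-bimodules in $e\mathbf{C}e$.
\end{lem}
\begin{proof}
Inserting the section between $P$ and $P^\vee$ splits the multiplication of $A$ as a map
of bimodules. So $A$ is separable and tensor products over $A$ exist. The section also
makes $P^\vee A P \rightrightarrows P^\vee P \to \one$ a split coequalizer, whence
$P^\vee \otimes_A P \cong \one$. Thus the functor is monoidal, with inverse
$M \mapsto P^\vee \otimes_A M \otimes_A P$.
\end{proof}

\subsection{Tilting Modules}\label{secTilt}

Let $F$ be a complex reductive group, possibly disconnected. We fix a smooth model of $F$
over a finitely generated ring, with split reductive identity component and constant
component group $\pi_0(F)$. This gives groups $F_\cO$ and $F_k$ for large $\cO$, and we
assume $p \nmid |\pi_0(F)|$. An $F_k$-module is \emph{tilting} if it is tilting for
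$F_k^\circ$. Let $\Tilt(F_\cO)$ be the category of $F_\cO$-modules that are free of finite
rank and have tilting reduction. It is closed under tensor products and duals. Reduction
modulo $\mathfrak{m}$ is full and induces a bijection on isomorphism classes. For
connected groups see \cite[Chapter II.E]{Jan03}. The general case follows by averaging
over $\pi_0(F)$.

Let $K$ be the simply connected cover of the derived group of $F^\circ$, and $X^+$ its set
of dominant weights. We write $\lambda \leqslant_T \mu$ if $T(\lambda)$ is a summand of
$T(\mu) \otimes N$ for some tilting $K_k$-module $N$. The equivalence classes of this
preorder are the \emph{weight cells}. They form a partially ordered set $\Cell(F^\circ)$
which depends only on $p$ and the root system. The group $\pi_0(F)$ acts on $X^+$ and on
$\Cell(F^\circ)$.

The following results for $F = G$ are only needed in Section \ref{secSL2}. Part (i) is
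proved in \cite[\S7]{AHR19} using the character formula of \cite{AMRW19}. Part (ii)
follows from the description of the lowest cell in \cite{Shi87}, and part (iii) is in
\cite{And04}.

\begin{thm}\label{thmWeight}
Let $p$ be larger than twice the Coxeter number of each simple factor of $G$.
\begin{enumerate}
\item Sending $w \in \fW$ to the weight cell of $w \cdot_p 0$ induces a bijection from the
      right $p$-cells in $\fW$ to $\Cell(G)$. Each weight cell is the set of weights in a
      union of lower closures of alcoves.
\item An element $w \in \fW$ lies in the lowest two-sided Kazhdan--Lusztig cell if and
      only if $w \cdot_p 0 \in (p-1)\rho + X^+$.
\item The map
      $\Theta(\bw) = \{(p-1)\rho + \lambda_0 + p\lambda \mid \lambda_0
      \text{ is $p$-restricted},\ \lambda \in \bw\}$
      is a bijection from $\Cell(G)$ to the set of weight cells contained in
      $(p-1)\rho + X^+$.
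\end{enumerate}
\end{thm}

\section{An Integral Form of Truncated Convolution}\label{secIntegral}

\subsection{Comparison of the Cell Preorders}

We begin by comparing the two kinds of cell ideals. Finite generation is used in a similar
way, for the antispherical module, in \cite{And04, AHR19}.

\begin{prop}\label{propIdeals}
For large $\cO$ and all $w \in W$, the sets $\{\kl{x} \mid x \cle[0]{L} w\}$ and
$\{\pkl{x} \mid x \cle[0]{L} w\}$ have the same span. The same holds for the right and
the two-sided preorders. In particular, $x \cle{L} w$ implies $x \cle[0]{L} w$, and
similarly for the other two preorders.
\end{prop}
\begin{proof}
There are finitely many left cells, so we may fix $w$. The span $I$ of the first set is a
left ideal, hence generated by finitely many of its elements $\kl{u}$. For large $\cO$
these satisfy $\pkl{u} = \kl{u}$. Let $\Omega$ be the set of all $x$ such that $\pkl{x}$
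occurs in a product $\kl{s_1} \cdots \kl{s_n}\kl{u}$ with $\kl{u}$ one of the generators.
These products span $I$, so $I$ lies in the span of $\{\pkl{x}\}_{x \in \Omega}$.

Conversely, each product is a non-negative combination of $p$-canonical basis elements,
and each of those is a non-negative combination of Kazhdan--Lusztig basis elements. No
cancellation can occur, so $\pkl{x} \in I$ for all $x \in \Omega$. Thus
$\{\pkl{x}\}_{x \in \Omega}$ is a basis of $I$. The base change between the two bases is
unitriangular, which forces $\Omega = \{x \mid x \cle[0]{L} w\}$.

The case of right ideals is symmetric, and a two-sided cell ideal is a sum of left cell
ideals.
\end{proof}

So every Kazhdan--Lusztig cell is a union of $p$-cells, and the images of the $\pkl{w}$
with $w \in \bc$ form a basis of $\heck(\bc)$. From now on we fix $\bc$ and assume that
$\cO$ is large enough for Proposition \ref{propIdeals} to hold and for $D$ to be defined
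over $\cO$.

\subsection{Admissible Objects}

We first split the projections $\pi_{M,N}$ by an explicit formula. The construction is
inspired by the separable Frobenius algebra structure on $B_{d_\Gamma}$ used in finite
type in \cite{MMMTZ23}.

\begin{lem}\label{lemSection}
\begin{enumerate}
\item For $N \in \JC$ there is a unique morphism $\kappa_N : N \to DN$ of degree $-a$ with
      $l_N \circ \eta \circ \kappa_N = \id_N$. It is natural in $N$.
\item For $M,N \in \JC$, consider the endomorphism
      $f_{M,N} = (r_M \otimes 1) \circ (1 \otimes \eta\kappa_N)$ of $MN$. Then
      $f_{M,N} = \sigma_{M,N} \circ \pi_{M,N}$ for a section $\sigma_{M,N}$ of
      $\pi_{M,N}$. In particular, $f_{M,N}$ is idempotent.
\end{enumerate}
\end{lem}
\begin{proof}
Decompose $DN$ as in \eqref{eqDecomp}. Morphisms $N \to DN$ of degree $-a$ are the same as
morphisms $N \to Z_a$ in $\JC$. By Theorem \ref{thmRHL}, the restriction of
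$l_N \circ \eta$ to $Z_a$ is an isomorphism onto $N$. This proves (i), with naturality
following from uniqueness.

By the interchange law we have $f_{M,N} = \eta \circ g$, where
$g = (r_M \otimes 1) \circ (1 \otimes \kappa_N)$ has degree $-2a$. Now decompose $MN$ as
in \eqref{eqDecomp}. The component of $g$ from $Z_i(i)$ to $Z_j(j)$ lies in
$\Hom^{j-i-2a}(Z_i,Z_j)$, which vanishes unless $i=-a$ and $j=a$. So $f_{M,N}$ factors as
$\sigma_{M,N} \circ \pi_{M,N}$. From \eqref{eqTriangle} and (i) we get
\[ \pi_{M,N} \circ f_{M,N} = \pi_{M,N} \circ (1 \otimes l_N\eta\kappa_N) = \pi_{M,N}. \]
As $\pi_{M,N}$ is a split epimorphism, it follows that
$\pi_{M,N} \circ \sigma_{M,N} = \id$.
\end{proof}

Let $\HC^\bc_\cO$ be the category with the same objects as $\HC_\cO$ whose morphisms are
the images in $\HC^\bc$ of the morphisms of $\HC_\cO$. We call these morphisms
\emph{integral}. In each degree they form a finitely generated $\cO$-module that spans the
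corresponding space of morphisms in $\HC^\bc$. Being a quotient of $\HC_\cO$, the category
$\HC^\bc_\cO$ is Krull--Schmidt, and in particular idempotent complete.

\begin{defn}
An object $M$ of $\HC^\bc_\cO$ is \emph{admissible} if its complexification lies in $\JC$
and the morphisms $l_M$, $r_M$ and $\kappa_M$ are integral. Let $\JC_\cO$ be the category
of admissible objects and integral morphisms of degree $0$.
\end{defn}

\begin{prop}\label{propMonoidal}
For large $\cO$, the category $\JC_\cO$ is idempotent complete and carries a monoidal
structure lifting that of $\JC$. A fixed object of $\JC$ is admissible for large $\cO$,
and a fixed morphism between iterated $*$-products of such objects is integral for large
$\cO$.
\end{prop}
\begin{proof}
The morphisms $l$, $r$ and $\kappa$ are natural, so sums and summands of admissible
objects are admissible. Let $M$ and $N$ be admissible. The idempotent $f_{M,N}$ is
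integral. Its image, shifted by $a$, is an object of $\HC^\bc_\cO$ with complexification
$M*N$, for which $\pi = \pi_{M,N}$ and $\sigma = \sigma_{M,N}$ are integral. By
\eqref{eqUnit} and the uniqueness in Lemma \ref{lemSection} (i) we have
\begin{gather*}
 l_{M*N} = \pi (l_M \otimes 1)(1 \otimes \sigma), \qquad
 r_{M*N} = \pi (1 \otimes r_N)(\sigma \otimes 1), \\
 \kappa_{M*N} = (1 \otimes \pi)(\kappa_M \otimes 1)\sigma.
\end{gather*}
Hence $M*N$ is admissible.

The product of two morphisms is $g * g' = \pi(g \otimes g')\sigma$. The associativity and
unit constraints and their inverses are composites of tensor products of identities and
the morphisms $\pi$, $\sigma$, $l$, $r$ and $\eta\kappa$. All of these are therefore
integral.

Finally, a fixed object of $\JC$, its three structure morphisms, and a fixed morphism
between products of such objects involve only finitely many complex coefficients. The
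idempotents $f_{M,N}$ that cut out the $*$-products do not depend on $\cO$. This gives the
last assertion. In particular, $D$ is admissible for large $\cO$.
\end{proof}

\begin{prop}\label{propAdm}
For large $\cO$ the following holds.
\begin{enumerate}
\item The indecomposable objects of $\JC_\cO$ are exactly the $\OB{w}$ with $w \in \bc$.
\item For $x,w \in \bc$ we have $x \cle{L} w$ if and only if $\OB{x}$ is a summand of
      $M * \OB{w}$ for some $M \in \JC_\cO$. The analogous statements hold for the right
      and two-sided preorders.
\end{enumerate}
\end{prop}
\begin{proof}
An indecomposable admissible object has the form $\OB{w}(j)$. By Proposition
\ref{propIdeals}, it is non-zero only if $w$ lies above or in $\bc$. Its complexification
then contains $B_w(j)$, so $w \in \bc$ and $j = 0$.

By Proposition \ref{propMonoidal}, the classes of admissible objects span a subring of
$\cJ$. For large $\cO$ this subring contains a finite generating set, so it equals $\cJ$.
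Hence the $\pkl{w}$ with $\OB{w}$ admissible span $\heck(\bc) = \cJ[v,v^{-1}]$. The
$\pkl{w}$ with $w \in \bc$ are linearly independent in $\heck(\bc)$, so all $\OB{w}$ with
$w \in \bc$ are admissible. This proves (i).

The object $M * \OB{w}$ is a shift of a summand of $M\,\OB{w}$, which gives one
implication in (ii). Conversely, suppose that $\pkl{x}$ occurs in $h\,\pkl{w}$. By Theorem
\ref{thmKL} (iii) and by (i), the element $h$ acts on $\heck(\bc)$ as left multiplication
by a $\Z[v,v^{-1}]$-linear combination of classes of admissible objects. So $\OB{x}$ is a
summand of $M * \OB{w}$ for one of these objects $M$. The other two preorders are treated
in the same way.
\end{proof}

\section{Rigidity of the Category of Tilting Modules}\label{secRigid}

In this section $F$ is an arbitrary complex reductive group, with a model as in Section
\ref{secTilt}. Given a representation $V$, a \emph{word} is a tensor product of copies of
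$V$ and $V^*$. A basis of $V$ determines a lattice $M_\cO$ in every word $M$. These
lattices are $F_\cO$-modules for large $\cO$.

\begin{thm}\label{thmRigid}
Let $U$ be a representation of $F$. There are a representation $V$ containing $U$ and a
finite set $\Sigma$ of $F$-morphisms between words such that the following holds for large
$\cO$.
\begin{enumerate}
\item The objects of $\Tilt(F_\cO)$ are the summands of sums of words $M_\cO$. Their
      classes span the representation ring of $F$.
\item Suppose we are given finitely generated $\cO$-submodules
      $L(M,N) \subseteq \Hom_F(M,N)$, for all words $M$ and $N$, which contain $\Sigma$
      and the identities and are closed under composition and tensor products. Then
      \[ L(M,N) = \Hom_{F_\cO}(M_\cO,N_\cO). \]
\end{enumerate}
\end{thm}

We prove the theorem in three lemmata. Choose a faithful representation $V$ that contains
the following as summands:
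\begin{itemize}
\item the representation $U$ and the regular representation of $\pi_0(F)$;
\item representations whose classes generate the representation ring of $F$, which is a
      finitely generated ring by \cite{Seg68};
\item representations whose highest weights for $F^\circ$ generate the monoid of dominant
      weights of $F^\circ$.
\end{itemize}

\begin{lem}
Part (i) of Theorem \ref{thmRigid} holds.
\end{lem}
\begin{proof}
For large $\cO$ the chosen summands are defined over $\cO$, and $V_k$ is a sum of simple
Weyl modules for $F_k^\circ$. So all words are tilting, and the classes of their summands
span the representation ring. Comparing highest weights shows that every indecomposable
tilting $F_k^\circ$-module is a summand of some $V_k^{\otimes n}$. A tilting $F_k$-module
$T$ is a summand of $\Ind_{F^\circ}^F T$, hence of a sum of modules
$V_k^{\otimes n} \otimes k[\pi_0(F)]$. These are summands of words, and the decomposition
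lifts to $\cO$.
\end{proof}

The next lemma is a first fundamental theorem of invariant theory which is uniform in $p$.
Good filtrations are used for a similar purpose in \cite{DM21}.

\begin{lem}\label{lemFFT}
There is a finite set $\Sigma$ such that, for large $\cO$, every $F_\cO$-morphism between
words is an $\cO$-linear combination of composites of tensor products of identities and
elements of $\Sigma$.
\end{lem}
\begin{proof}
As $F$ is reductive, $Z = \GL(V)/F$ is affine. Choose a finite sum of words
$E = \bigoplus_j E_j$ and a $\GL(V)$-map $E \to \C[Z]$ whose image generates $\C[Z]$ as an
algebra. Evaluation at the base point gives $F$-maps $\epsilon_j : E_j \to \C$. Let
$\Sigma$ consist of the $\epsilon_j$ together with the flips, evaluations and
coevaluations for $V$ and $V^*$.

Let $I$ be the kernel of $\Sym(E) \to \C[Z]$. Since $\Sym(E)$ has finite global dimension
and $\GL(V)$ is linearly reductive, $I$ has a finite equivariant resolution whose terms
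are equivariant summands of modules $\Sym(E) \otimes N$, with $N$ a finite sum of words.
Choose a finitely generated ring $\Lambda$ over which all these data are defined. We may
arrange that over $\Lambda$ the resolution is exact, $Z$ is flat, $\GL(V) \to Z$ is an
$F$-torsor, and $(\dim E)!$ is invertible. If $\Lambda \subseteq \cO$, the resolution
remains exact over $k$, and $k[Z]$ is induced from the trivial $F_k$-module.

We now work over $k$. Call a rational $\GL(V)$-module $N$ \emph{acyclic} if
$\Ext^i(M,N) = 0$ for all $i>0$ and all words $M$. Words are acyclic, because they are
tilting modules for $\GL(V)$. Acyclic modules are closed under direct sums, summands,
extensions and tensoring with words. A module with a finite left resolution by acyclic
modules is acyclic. For $n \geqslant 1$ we have the exact Koszul complex
\[ \cdots \to \Sym^{n-2}E \otimes {\textstyle\bigwedge^2} E \to \Sym^{n-1}E \otimes E
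   \to \Sym^n E \to 0, \]
in which each $\bigwedge^i E$ is a summand of $E^{\otimes i}$. By induction on $n$, both
$\Sym^n E$ and the kernel of $\Sym^{n-1}E \otimes E \to \Sym^n E$ are acyclic. A second
induction shows that the kernel of $E^{\otimes n} \to \Sym^n E$ is acyclic. The resolution
shows that $I$ is acyclic. Consequently, for every word $M$ the map
\[ \bigoplus_{n \geqslant 0} \Hom_{\GL(V)}(M, E^{\otimes n}) \longrightarrow
   \Hom_{\GL(V)}(M,k[Z]) = \Hom_{F_k}(M,k) \]
is surjective. This map is given by composition with tensor products of the $\epsilon_j$.

By the first fundamental theorem for $\GL(V)$ (see \cite{DCP76}), flips, evaluations and
coevaluations generate all $\GL(V)$-morphisms between words. So the morphisms generated by
$\Sigma$ span $\Hom_{F_k}(M_k,k)$. The module $\Hom_{F_\cO}(M_\cO,\cO)$ is saturated in
$M_\cO^*$. It is therefore finitely generated, and its reduction embeds in
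$\Hom_{F_k}(M_k,k)$. By Nakayama's lemma it is spanned by the morphisms generated by
$\Sigma$. Morphisms with an arbitrary word as target are reduced to this case by duality.
\end{proof}

It remains to see that the tilting form cannot be enlarged. We use the splitting property
of Steinberg modules, which also plays a central role in \cite{BEO23}.

\begin{lem}
Part (ii) of Theorem \ref{thmRigid} holds.
\end{lem}
\begin{proof}
By Lemma \ref{lemFFT}, $L$ contains all $F_\cO$-morphisms between words. Using part (i),
we may therefore extend $L$ to all objects of $\Tilt(F_\cO)$. Suppose that $L$ is strictly
larger than the tilting form. By duality there are a word $N$ and an element of $L(\C,N)$
of the form $\varpi^{-1}g$, where $0 \neq \varpi \in \mathfrak{m}$ and
$g : \cO \to N_\cO$ is an $F_\cO$-morphism with non-zero reduction $\bar g$.

Let $\mathrm{St}_r$ be the Steinberg module of $F_k^\circ$ of highest weight
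$(p^r-1)\rho$, which lies in the root lattice since $p$ is odd. Let $N'$ be any
finite-dimensional $F_k^\circ$-module. For $r$ large, $(p^r-1)\rho + \mu$ is dominant for
all weights $\mu$ of $N'$ and of its dual. The tensor identity and Kempf's vanishing
theorem then show that $\mathrm{St}_r \otimes N'$ and its dual have good filtrations. So
$\mathrm{St}_r \otimes N'$ is tilting.

Apply this to the cokernel of $\bar g$, and let $T \in \Tilt(F_\cO)$ lift
$\Ind_{F^\circ}^F \mathrm{St}_r$. The injection
$1 \otimes \bar g : T_k \to T_k \otimes N_k$ has tilting source and tilting cokernel, so
it splits. Lift a retraction to $h : T \otimes N_\cO \to T$. Then $u = h(1 \otimes g)$ is
an automorphism of $T$, and
\[ \varpi^{-1}\id_T = u^{-1} h\, (1 \otimes \varpi^{-1} g) \in L(T,T). \]
So $L(T,T)$ contains $\varpi^{-n}\id_T$ for all $n$. This is impossible, because it is a
finitely generated $\cO$-module.
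\end{proof}

\section{The \texorpdfstring{$p$}{p}-Canonical Basis in a Two-Sided Cell}\label{secBasis}

We return to the cell $\bc$ and the group $F = Z_G(\phi_0)$. As before, $K$ is the simply
connected cover of the derived group of $F^\circ$.

\subsection{The Algebra \texorpdfstring{$A$}{A}}

We recall the description of $\JC$ from \cite{BO04} in the form that we need. For each
left cell $\Gamma \subseteq \bc$ choose $w_\Gamma \in \Gamma \cap \fW$, taking
$w_\Gamma = d_0$ if $d_0 \in \Gamma$. Put $P = \bigoplus_\Gamma B_{w_\Gamma}$. The
evaluation $P^\vee * P \to D$ has a non-zero component in each simple summand
$B_{d_\Gamma}$, and these summands are pairwise non-isomorphic. So it has a section. By
Lemma \ref{lemMorita} and Theorem \ref{thmBez}, $A = P * P^\vee$ is a separable algebra in
$\Rep(F)$, and $\JC$ is equivalent to the category of $A$-bimodules in $\Rep(F)$. We write
$L_w$ for the simple bimodule corresponding to $B_w$.

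As a $\C$-algebra $A$ is semisimple, so
\[ A = \prod_{y \in Y} \End(E_y) \]
for a finite set $Y$, on which $F$ acts through $\pi_0(F)$. The action of $K$ on each
factor lifts uniquely to $E_y$. The summand $B_{d_0}$ of $P$ contributes a factor $\C$,
indexed by a fixed point $y_0 \in Y$. As a module for $K$, every bimodule $M$ decomposes
as
\begin{equation}\label{eqEntries}
 M = \bigoplus_{y,y' \in Y} E_y \otimes M_{y,y'} \otimes E_{y'}^*, \qquad
 (M \otimes_A N)_{y,y'} = \bigoplus_{z \in Y} M_{y,z} \otimes N_{z,y'}.
\end{equation}
We call the $K$-modules $M_{y,y'}$ the \emph{entries} of $M$.

\begin{defn}
The \emph{type} of $w \in \bc$ is the set of triples
$(y,y',\lambda) \in Y \times Y \times X^+$ such that $(L_w)_{y,y'}$ contains the simple
$K$-module of highest weight $\lambda$.
\end{defn}

By Clifford theory the type of $w$ is a single $\pi_0(F)$-orbit. It does not depend on
$p$. An element $w \in \bc$ lies in $\fW$ if and only if $B_{d_0} * B_w \neq 0$, that is,
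if and only if the triples in its type have first entry $y_0$.

For large $\cO$ the algebra $A$ has an $F_\cO$-stable model
$A_\cO = \prod_y \End(E_{y,\cO})$, in which each $E_{y,\cO}$ is a tilting $K_\cO$-module
whose rank is invertible in $\cO$. Let $\Tilt(A_\cO)$ be the category of
$A_\cO$-bimodules in $\Tilt(F_\cO)$. It is a rigid monoidal category. Formula
\eqref{eqEntries} holds for its objects. Their entries are tilting $K_\cO$-modules, since
$M_{y,y'}$ is a summand of $E_y^* \otimes M \otimes E_{y'}$.

\subsection{Identification of the Integral Form}

\begin{thm}\label{thmEquiv}
For large $\cO$, the equivalence of $\JC$ with the category of $A$-bimodules in $\Rep(F)$
lifts to a monoidal equivalence $\JC_\cO \simeq \Tilt(A_\cO)$.
\end{thm}
\begin{proof}
Apply Theorem \ref{thmRigid} with $U = A$, and view $V$ and $V^*$ as objects of $\JC^0$.
By Proposition \ref{propMonoidal}, for large $\cO$ the objects $V$, $V^*$, $P$, $P^\vee$
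and $B_{d_0}$ are admissible, and the following morphisms are integral:
\begin{itemize}
\item the elements of $\Sigma$;
\item the evaluation and coevaluation of $P$, and a section of the evaluation;
\item the two maps exhibiting $P * P^\vee = A$ as a summand of $V$.
\end{itemize}

For words $M$ and $N$, let $L(M,N) \subseteq \Hom_F(M,N)$ be the set of morphisms that are
integral between the corresponding $*$-products in $\JC_\cO$. These modules satisfy the
hypotheses of Theorem \ref{thmRigid} (ii). So they are the spaces of $F_\cO$-morphisms.
Passing to sums and summands, we obtain a fully faithful monoidal functor
\[ \Tilt(F_\cO) \longrightarrow \JC^0_\cO, \]
where $\JC^0_\cO$ consists of the admissible objects with complexification in $\JC^0$. Its
image is closed under summands, and the classes of the objects in the image span the
Grothendieck group of $\JC^0$ by Theorem \ref{thmRigid} (i). The classes of the
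indecomposable admissible objects are linearly independent. Hence the functor is an
equivalence.

Under this equivalence $P * P^\vee$ corresponds to the lattice $A \cap V_\cO$, which is
$A_\cO$ for large $\cO$. The theorem now follows from Lemma \ref{lemMorita} applied to
$\JC_\cO$.
\end{proof}

Let $T_w \in \Tilt(A_\cO)$ correspond to $\OB{w}$. By Proposition \ref{propAdm}, the $T_w$
with $w \in \bc$ are all the indecomposable tilting bimodules. The complexification of
$\OB{w}$ has class $\pkl{w}$, so we obtain the formula in Theorem \ref{thmBasis}. It
remains to compare highest weights.

We will use the following observation repeatedly. The group
$\bar F = F/[F^\circ,F^\circ]$ is an extension of $\pi_0(F)$ by a torus. Taking
$\bar F$-invariants is therefore exact over $\cO$ and commutes with extension of scalars.
If $\Hom_K(M,N)$ denotes the module of $K_\cO$-equivariant bimodule maps, then
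$\Hom(M,N) = \Hom_K(M,N)^{\bar F}$ in $\Tilt(A_\cO)$.

\begin{lem}\label{lemType}
The set of triples $(y,y',\lambda)$ such that $T(\lambda)$ is a summand of $(T_w)_{y,y'}$
is the type of $w$.
\end{lem}
\begin{proof}
Call this set $\theta(w)$. The quotient of $\End_K(T_w)$ by its radical is a product of
matrix algebras over $k$ indexed by $\theta(w)$. Its $\bar F$-invariants form a quotient
of the local ring $\End(T_w)$, so they contain no non-trivial idempotent. Hence
$\theta(w)$ is a single orbit.

We now argue by induction on the Bruhat order. Looking at highest weights, we find a
summand $L_x$ of $T_w \otimes \C$ such that $x$ has type $\theta = \theta(w)$. Then
$x \leqslant w$. Suppose that $x < w$, so that $\theta(x) = \theta$ by induction. Put
$T = T_x \oplus T_w$. All weights $\lambda$ occurring in $\theta$ have the same height, so
the action on highest weight spaces gives an $\bar F$-equivariant surjection
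\[ \End_K(T) \longrightarrow \mathcal{S} = \prod_{(y,y',\lambda) \in \theta}
   \End_\cO\bigl(\Hom_{K}(\Delta(\lambda), T_{y,y'})\bigr). \]
It induces a surjection from $\End(T)$ onto $(\mathcal{S} \otimes k)^{\bar F}$. The latter
algebra is semisimple, being the ring of invariants of a linearly reductive group in a
semisimple algebra.

Let $e_x, e_w \in \End(T)$ be the projections onto the two summands. Since $L_x$ occurs in
both $T_x \otimes \C$ and $T_w \otimes \C$, the free $\cO$-module
$e_x \mathcal{S}^{\bar F} e_w$ is non-zero, and so is its reduction. The images of $e_x$
and $e_w$ in $(\mathcal{S} \otimes k)^{\bar F}$ are thus primitive idempotents in the same
simple factor. It follows that some composite $T_x \to T_w \to T_x$ is invertible. Then
$T_x \cong T_w$, a contradiction. So $x = w$.
\end{proof}

This completes the proof of Theorem \ref{thmBasis}.

\section{Classification of \texorpdfstring{$p$}{p}-Cells}\label{secCells}

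Throughout this section $\cO$ is large.

\subsection{The \texorpdfstring{$p$}{p}-Cell Preorders on a Kazhdan--Lusztig Cell}

\begin{lem}\label{lemExist}
For all $y,y' \in Y$ and $\bw \in \Cell(F^\circ)$, there is an element of $\bc$ whose type
contains a triple $(y,y',\nu)$ with $\nu \in \bw$.
\end{lem}
\begin{proof}
Let $\lambda \in \bw$. The weights of $N = T(\lambda) \otimes T(\lambda)^*$ lie in the
root lattice, so we may view $N$ as a tilting $F^\circ_\cO$-module. The $(y,y')$-entry of
the tilting bimodule $A_\cO \otimes \Ind_{F^\circ}^F N \otimes A_\cO$ has
$N' = E_y^* \otimes N \otimes E_{y'}$ as a summand.

Every indecomposable summand $T(\nu)$ of $N'$ satisfies $\nu \leqslant_T \lambda$. On the
other hand, $E_y$ and $E_{y'}$ have invertible rank, so $T(\lambda)$ is a summand of
$N' \otimes E_y \otimes E_{y'}^* \otimes T(\lambda)$. Hence some summand $T(\nu)$ of $N'$
has $\nu \in \bw$. Now apply Lemma \ref{lemType}.
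\end{proof}

\begin{thm}\label{thmOrder}
Let $x,w \in \bc$ have the types of $(y,y',\lambda)$ and $(z,z',\mu)$ respectively. Then
\begin{align*}
 x \cle{L} w &\iff y' = gz' \text{ and } \lambda \leqslant_T g\mu
     &&\text{for some } g \in \pi_0(F),\\
 x \cle{R} w &\iff y = gz \text{ and } \lambda \leqslant_T g\mu
     &&\text{for some } g \in \pi_0(F),\\
 x \cle{LR} w &\iff \lambda \leqslant_T g\mu
     &&\text{for some } g \in \pi_0(F).
\end{align*}
\end{thm}
\begin{proof}
By Proposition \ref{propAdm}, Theorem \ref{thmEquiv} and Lemma \ref{lemSplit}, we have
$x \cle{L} w$ if and only if the evaluation
\[ T_x \otimes_A T_w^\vee \otimes_A T_w \longrightarrow T_x \]
has a section. Since taking $\bar F$-invariants is exact, it has a section if and only if
it has a $K$-equivariant one.

By \eqref{eqEntries}, restriction to $K$ is a monoidal functor to the category of
$Y \times Y$-matrices of tilting $K$-modules. We apply Lemma \ref{lemSplit} in that
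category. It shows that $x \cle{L} w$ if and only if the matrix of $T_x$ is a summand of
the product of some matrix with the matrix of $T_w$. This means that for every summand
$T(\lambda')$ in a column of $T_x$ there is a summand $T(\mu')$ in the same column of
$T_w$ with $\lambda' \leqslant_T \mu'$. By Lemma \ref{lemType}, the summands of $T_x$ and
of $T_w$ each form a single orbit. This proves the first equivalence, and the second is
symmetric.

If $x \cle{LR} w$, then $T(\lambda)$ is a summand of an entry of
$M \otimes_A T_w \otimes_A M'$ for some tilting bimodules $M$ and $M'$. So
$\lambda \leqslant_T g\mu$ for some $g$. Conversely, suppose that
$\lambda \leqslant_T g\mu$. Lemma \ref{lemExist} provides $u \in \bc$ whose type contains
$(gz,y',\nu)$ with $\nu$ in the weight cell of $\lambda$. The first two equivalences give
$x \cle{L} u \cle{R} w$.
\end{proof}

\begin{cor}\label{corCells}
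The two-sided $p$-cells in $\bc$ are in bijection with $\Cell(F^\circ)/\pi_0(F)$. Let $J$
be the one corresponding to the orbit of $\bw$.
\begin{enumerate}
\item The left $p$-cells in $J$ are in bijection with the orbits on $Y$ of the stabilizer
      of $\bw$ in $\pi_0(F)$.
\item The left $p$-cells in $J$ are pairwise incomparable.
\item The set $J \cap \fW$ is a single right $p$-cell, and it meets $(\fW)^{-1}$.
\end{enumerate}
\end{cor}
\begin{proof}
When a finite group acts on a partially ordered set, distinct elements of an orbit are
incomparable. So Theorem \ref{thmOrder} has the following consequences. Let $w \in \bc$
have the type of $(y,y',\lambda)$, and let $\bw$ be the weight cell of $\lambda$. Then the
left, right and two-sided $p$-cells of $w$ are determined by, and determine, the orbits of
$(y',\bw)$, of $(y,\bw)$ and of $\bw$ respectively. All orbits occur by Lemma
\ref{lemExist}. This proves the first assertion and (i).

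For (ii), let $x, w \in J$ with $x \cle{L} w$. In the notation of Theorem \ref{thmOrder}
we have $y' = gz'$ and $\lambda \leqslant_T g\mu$ for some $g$. The weight cells of
$\lambda$ and $g\mu$ lie in the same orbit, so they are equal. Hence $w \cle{L} x$.

The elements of $J \cap \fW$ are those with $y = y_0$. As $y_0$ is a fixed point, the
pairs $(y_0,g\bw)$ form a single orbit, so these elements form one right $p$-cell. Lemma
\ref{lemExist} with $y = y' = y_0$ gives an element of it in $(\fW)^{-1}$.
\end{proof}

By Proposition \ref{propIdeals}, every two-sided $p$-cell lies in one of the finitely many
cells $\bc$. Thus we have proved parts (iii) and (iv) of Theorem \ref{thmMain} for every
two-sided $p$-cell.

\subsection{Sequences of Commuting \texorpdfstring{$\SL_2$}{SL2}-Homomorphisms}
\label{secSL2}

The set $\Phi(G)$ makes sense for any connected reductive group $G$. Like $\Cell(G)$, it
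depends only on the adjoint quotient. Splitting off the first term of a sequence gives
\begin{equation}\label{eqPhi}
 \Phi(G) = \bigsqcup_{\phi_0} \Phi\bigl(Z_G(\phi_0)^\circ\bigr)/Z_G(\phi_0),
\end{equation}
where $\phi_0$ runs over representatives of the conjugacy classes of homomorphisms
$\SL_2 \to G$. We have just obtained the same recursion for weight cells.

\begin{prop}\label{propBeta}
For almost all $p$ there is a bijection $\beta_G : \Cell(G) \to \Phi(G)$ that commutes
with all automorphisms of $G$.
\end{prop}
\begin{proof}
We may assume that $G$ is adjoint and non-trivial, and we use induction on $\dim G$. Only
finitely many root systems occur in the induction, so only finitely many primes are
excluded. Theorem \ref{thmWeight} (i) and Corollary \ref{corCells} give a bijection
\[ \Cell(G) \overset{\sim}{\longrightarrow}
   \bigsqcup_{\phi_0} \Cell\bigl(Z_G(\phi_0)^\circ\bigr)/Z_G(\phi_0). \]
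It can be described as follows. A weight cell contains $w \cdot_p 0$ for some
$w \in \fW \cap (\fW)^{-1}$. This element is labelled by a pair $(\phi_0,L)$, and we take
$\phi_0$ together with the weight cell of a highest weight of $L$. By the remark after
Theorem \ref{thmBez}, the bijection commutes with automorphisms of $G$.

Let $\Cell'(G)$ and $\Phi'(G)$ be the subsets on which $\phi_0$ is non-trivial. For such
$\phi_0$ we have $\dim Z_G(\phi_0) < \dim G$. The induction hypothesis and \eqref{eqPhi}
therefore give an equivariant bijection $\Cell'(G) \to \Phi'(G)$.

By Theorem \ref{thmWeight}, the complement of $\Cell'(G)$ is the image of the injective
equivariant map $\Theta$. This map strictly increases the minimal height of the weights in
a cell. Hence every weight cell is $\Theta^n(\bw)$ for a unique $n \geqslant 0$ and a
unique $\bw \in \Cell'(G)$. Likewise, every element of $\Phi(G)$ arises from a unique
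element of $\Phi'(G)$ by prepending $n$ trivial homomorphisms, for a unique
$n \geqslant 0$. Matching these two descriptions defines $\beta_G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
Only (i) and (ii) remain. Let $\bc$ correspond to $\phi_0$ and put $F = Z_G(\phi_0)$. By
Corollary \ref{corCells} and Proposition \ref{propBeta}, the two-sided $p$-cells in $\bc$
are in bijection with $\Phi(F^\circ)/F$. Taking the union over all $\bc$ and using
\eqref{eqPhi} gives (i).

The stabilizer in $F$ of the $F^\circ$-conjugacy class of $(\phi_1,\phi_2,\dots)$ is
$F^\circ \cdot Z_G(\phi)$. Since $\beta_{F^\circ}$ is $F$-equivariant and $F^\circ$ acts
trivially on $Y$, part (ii) follows from Corollary \ref{corCells} (i).
\end{proof}

\section{Examples}\label{secEx}

\begin{ex}
Let $G = \mathrm{PGL}_2$, so that $W$ is infinite dihedral, and let
$\bc = W \setminus \{e\}$. Then $F = G$, $K = \SL_2$ and $A = \C \times \End(\C^2)$. An
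element $w$ of length $n+1$ has a type $(y,y',n)$, where $y$ and $y'$ record the first and
the last letter of $w$. Theorem \ref{thmBasis} expresses $\pkl{w}$ through the character
of the tilting $\SL_2$-module $T(n)$, in agreement with \cite{JW17}. The two-sided
$p$-cells in $\bc$ are the sets $\{w \mid p^r \leqslant l(w) < p^{r+1}\}$ for
$r \geqslant 0$. A complete sequence has exactly one non-trivial term, and $\{e\}$
corresponds to the sequence in which this term is $\phi_0$.
\end{ex}

\begin{ex}
Let $G$ be of type $G_2$. The centralizer of a long root $\SL_2$ is a short root $\SL_2$
and vice versa, and the diagonal in their product is subregular. The regular and
subregular homomorphisms have finite centralizers. A complete sequence thus consists
either of a regular homomorphism in some position, or of a long and a short root $\SL_2$
in positions $m$ and $n$. Here $m = n$ stands for the subregular homomorphism. So for
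almost all $p$ the two-sided $p$-cells of $\widetilde{G}_2$ are indexed by
$\mathbb{N} \sqcup \mathbb{N}^2$.
\end{ex}

The next example shows that Theorem \ref{thmMain} (iv) does not hold for all primes. It
is the affine version of a known phenomenon in type $G_2$ (see \cite{EJ21}).

\begin{ex}
Let $G$ be of type $G_2$ and $p = 3$. Let $s \in W_{\mathrm f}$ be the simple reflection
with $\alpha_s$ short. Then $\alpha_s^\vee(\alpha_t) = 0$ in $k$ for all
$t \in S \setminus \{s\}$. So the ideal generated by these $\alpha_t$ in the polynomial
ring of the realization is stable under $s$ and under its Demazure operator. Let $\bar R$
be the quotient by this ideal.

There is a monoidal functor from the diagrammatic category over $k$ to $\bar R$-bimodules
which sends $B_s$ to a shift of $\bar R \otimes_{\bar R^s} \bar R$ and kills every diagram
containing another colour. Indeed, the only defining relations that involve a colour
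$t \neq s$ in some of their terms but not in all of them are those that equate a barbell
with $\alpha_t$. Hence $B_s$ is not a summand of any Bott--Samelson object containing a
letter $t \neq s$. It follows that $\{s\}$ is a two-sided $3$-cell. It does not meet
$\fW$.
\end{ex}

Finally, we show that Property A does not extend to all crystallographic Coxeter systems.

\begin{ex}
Let $p \geqslant 5$ and $S = \{s,t,u\}$. Consider the generalized Cartan matrix with
\[ \alpha_s^\vee(\alpha_t) = \alpha_t^\vee(\alpha_u) = \alpha_u^\vee(\alpha_s) = -p \]
and all other off-diagonal entries equal to $-1$. We work over $k$. The morphisms
$B_s \to B_sB_tB_s$ and $B_sB_tB_s \to B_s$ have degree at least $0$. In degree $0$ each
of the two spaces is one-dimensional, and the composite of their standard generators is
$\alpha_s^\vee(\alpha_t)\,\id$. The same holds for any two letters. As
$\alpha_t^\vee(\alpha_s) = -1$, the object $B_t$ is a summand of $B_tB_sB_t$, so
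\[ t \cle{L} st \cle{R} s. \]
Permuting the letters cyclically, we see that $s$, $t$, $u$ and $st$ lie in one two-sided
$p$-cell.

Suppose that $s \cle{R} st$. By the mirror image of Lemma \ref{lemSplit}, the evaluation
$B_sB_tB_tB_s \cdot B_s \to B_s$ has a section. The dot $B_s \to \one$, which has degree
$1$, then factors through $B_sB_tB_tB_s$. So it is a sum of composites
$B_s \to B_sB_tB_s \to \one$. Morphisms $B_sB_tB_s \to \one$ have degree at least $1$, and
those of degree $1$ are multiples of the degree $0$ map to $B_s$ followed by the dot.
Therefore every such composite of degree $1$ is a multiple of
$\alpha_s^\vee(\alpha_t) = 0$. This is a contradiction. Hence $st$ and $s$ lie in distinct
but comparable right $p$-cells of the same two-sided $p$-cell.
\end{ex}

\end{document}
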